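\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cB}{\mathcal B}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{question}[ithm]{Question}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{para}[equation]{}

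\begin{document}

\title{Recognizing ruled varieties from their birational groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the group of birational transformations of a variety $X$ is isomorphic, as an abstract group, to a Cremona group. Must $X$ be rational? For complex varieties the answer is yes, by work of Cantat and of Regeta, Urech and van Santen.

We treat this question over every uncountable field. The field may have any characteristic, and need not be algebraically closed or perfect. The answer is yes over uncountable algebraically closed fields of characteristic $p$, over $\RR$, and over all local fields. It is no over certain other fields, and we describe the form that any counterexample must take. More generally, we show that the function field of a ruled variety over an uncountable field can be recovered from its group of birational transformations.
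\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field. By a $k$-variety we mean a geometrically integral, separated $k$-scheme of finite type. For such an $X$, let $\Bir(X)$ be the group of birational transformations of $X$ over $k$. For $n\ge1$, the Cremona group of rank $n$ is $\Cr_n(k)=\Bir(\PP^n_k)$.

\begin{question}\label{q}
Suppose that $\Bir(X)$ and $\Cr_n(k)$ are isomorphic as abstract groups. Is $X$ birational to $\PP^n$ over $k$?
\end{question}

For $k=\CC$, Cantat \cite{Can} proved that it is if $\dim X=n$, and Regeta, Urech and van Santen \cite{RUS} removed the assumption on the dimension. Over other fields the question asks for more. In characteristic $p$, the group has to tell $\PP^n$ apart from its irrational purely inseparable covers. Over $\RR$ or $\Q_p$, it has to tell rational varieties apart from those which are only geometrically rational, or stably rational.

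Following Pop \cite{Pop}, call a field \emph{large} if every smooth curve over it with one rational point has infinitely many. Separably closed fields, real closed fields, and fields with a nontrivial henselian valuation are large.

\begin{ithm}\label{main1}
Let $k$ be an uncountable field, and $X$ a $k$-variety with $\Bir(X)\simeq\Cr_n(k)$. Then $X$ is birational over $k$ to $Z\times\PP^n$, for a $k$-variety $Z$ whose function field is isomorphic to $k$ as an abstract field.

If $k$ is large, or if $\dim X\le n$, then $X$ is birational to $\PP^n$ over $k$.
\end{ithm}

So Question \ref{q} has a positive answer over $\RR$, $\Q_p$ and $\FF_q(\!(t)\!)$, and over every uncountable algebraically closed field. For some fields the factor $Z$ does occur, and then the answer is negative; see \ref{example}.

Theorem \ref{main1} is deduced from a statement about all ruled varieties, in which the two ground fields are not assumed to be related (see Theorem \ref{thm:main} and Proposition \ref{prop:jonq}).

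\begin{ithm}\label{main2}
Let $k'$ be an uncountable field, $Y_0$ a $k'$-variety, and $Y=Y_0\times\PP^1$. Let $X$ be a variety over any field $k$, and let
\[
\varphi:\Bir(Y)\longrightarrow\Bir(X)
\]
be an isomorphism of groups. Then there is an isomorphism of fields $\theta:k'(Y)\to k(X)$, with $k\subset\theta(k'(Y_0))$, which induces $\varphi$ on the subgroup of transformations preserving the fibration $Y\to Y_0$.
\end{ithm}

In particular, whether a variety over an uncountable field is ruled over that field depends only on its birational group. We record two further consequences. The first is a birational Torelli theorem.

\begin{icor}\label{main3}
In Theorem \ref{main2}, suppose that $k$ and $k'$ are large. Then $\theta(k')=k$. Thus $X$ is birational to the base change of $Y$ along an isomorphism $k'\simeq k$.
\end{icor}

The second extends a theorem which D\'eserti \cite{Des} proved for $\Cr_2(\CC)$.

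\begin{icor}\label{main4}
Let $k$ be an uncountable algebraically closed field of any characteristic. Every automorphism of $\Cr_2(k)$ is the composite of an inner automorphism and one induced by an automorphism of $k$.
\end{icor}

Uncountability is used throughout. We do not answer Question \ref{q} over countable fields such as $\bar\Q$ or $\bar\FF_p$.

\medskip\noindent
{\bf Historical Remarks.}
\begin{enumerate}
\item For complex varieties, Corollary \ref{main3} is due to Chen, Esser, Regeta, Urech and van Santen \cite{CERUS}. As far as we know, the earlier answers to Question \ref{q} with no hypothesis on $\dim X$, and the earlier forms of Corollary \ref{main3}, concern uncountable algebraically closed fields of characteristic zero.
\item The first stage of our argument is not new in spirit. The use of uncountability and of maximal commutative subgroups to find algebraic families inside an abstract group appears in \cite{Des}, in the work of Cantat, Regeta and Xie on affine space \cite{CRX}, and in \cite{RUS}. Proposition \ref{prop:comm} is a version, over an arbitrary field, of the structure theorems for commutative subgroups in \cite{CRX} and \cite{RUS}. The argument with families of maximal dimension goes back to Ramanujam \cite{Ram}.
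\end{enumerate}

\medskip\noindent
{\bf Idea of Proof.} Put $E=k'(Y_0)$, and consider the transformations $t\mapsto at+c$ of $\PP^1_E$. The translations form a maximal commutative subgroup of $\Bir(Y)$. We show that $\varphi$ carries it onto $H(F)$, where $H$ is a commutative algebraic group over a subfield $F\subset k(X)$. The goal is to prove that $H=\Ga$ and $F\simeq E$.

In characteristic $p$ the field $F$ is usually imperfect, even when $k$ is algebraically closed. So $H$ might be a wound unipotent group, and then it gives no ruling of $X$. To exclude this we use the homotheties $t\mapsto at$ three times. They first produce a rational curve in $H$. Evaluating the identity $(1+a)c=c+ac$ along this curve, and using the independence of field automorphisms, we then find that they fix $F$. Finally they produce a nontrivial action of a torus on $H$, which a wound group does not admit.

\section{Preliminary results}

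\subsection{Families of birational transformations}

\begin{para}
Let $L/k$ be a finitely generated field extension. We write $\Bir(L/k)$ for the group of $k$-automorphisms of $\Spec L$, and let it act on $L$ by $f\mapsto(g^{-1})^*f$. If $L=k(X)$, this group is $\Bir(X)$. Every field between $k$ and $L$ is finitely generated over $k$, so these fields satisfy the ascending chain condition. ``Countable'' includes ``finite''.

A set of rational points which is dense in a scheme of finite type over a field remains dense after any field extension. An integral scheme with such a set of points is geometrically integral. We use both facts without comment.
\end{para}

\begin{para}\label{hilb}
For the rest of this subsection, $X$ is a projective variety over a field $F$, and $L=F(X)$. We write $x\in X(L)$ for the generic point.

Let $\cB$ be the locus in the Hilbert scheme of $X\times X$ which parametrizes the geometrically integral subschemes mapping birationally to both factors. It is open, because geometric integrality is an open condition and the degrees of the two projections are locally constant. So $\cB$ is a countable disjoint union of quasi-projective $F$-schemes, and $\cB(F')=\Bir(X_{F'})$ for every field $F'\supset F$. Inversion is an automorphism of $\cB$.

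Geometrically integral subschemes of bounded degree have only finitely many Hilbert polynomials \cite{Kle}. Hence a set of transformations whose graphs have bounded degree lies in a subscheme of $\cB$ of finite type.
\end{para}

\begin{para}
A \emph{family} is an $F$-variety $S$ with a rational map $m:S\times X\dashrightarrow X$ such that, for every $s\in S$, the map $m$ is defined at the generic point of the fibre over $s$, and restricts to a birational transformation $m_s$ of that fibre.

A subvariety $S\subset\cB$ is a family. Indeed, the universal graph is flat over $S$ and proper over $S\times X$. By the fibrewise criterion, it maps isomorphically to $S\times X$ over a neighbourhood of the generic point of each fibre. If $(S,m)$ and $(S',m')$ are families, then so is $S'\times S$, with the transformations $m'_{s'}m_s$.

Given a family $S$, the rational map $S_L\dashrightarrow X_L$, $s\mapsto m_sx$, is defined at every point of $S(F)$. Let $W(S)\subset X_L$ be the closure of its image. It is irreducible.

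Let $\Gamma\subset\Bir(X)$ be a subgroup. We call $S$ a \emph{$\Gamma$-family} if the points $s\in S(F)$ with $m_s\in\Gamma$ are dense in $S$, and $m_s=1$ for one of them. A product of $\Gamma$-families is a $\Gamma$-family.
\end{para}

\begin{lemma}\label{lem:dense}
If $L^\Gamma=F$, then $\Gamma x$ is dense in $X_L$.
\end{lemma}
\begin{proof}
It suffices to show that the map $L\otimes_FL\to\prod_{\gamma\in\Gamma}L$, $a\otimes b\mapsto(a\gamma(b))_\gamma$, is injective. Otherwise choose a nonzero element $\sum_{i=1}^ra_i\otimes b_i$ of the kernel, with the $b_i$ linearly independent over $F$, with $r$ minimal, and with $a_1=1$. The kernel is stable under the action of $\Gamma$ on the first factor. By minimality every $a_i$ is fixed by $\Gamma$, and so lies in $F$. Then $\sum a_ib_i=0$ contradicts the independence of the $b_i$.
\end{proof}

\begin{lemma}\label{lem:family}
Suppose that every subgroup of countable index in $\Gamma$ has fixed field $F$. Then $W(S)=X_L$ for some $\Gamma$-family $S$.
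\end{lemma}
\begin{proof}
Choose a $\Gamma$-family $S$ with $\dim W(S)$ maximal. For any $\Gamma$-family $S'$, the irreducible set $W(S'\times S)$ contains both $W(S)$ and $W(S')$. Hence $W(S')\subset W(S)$.

Let $\Gamma_1$ be the set of elements of $\Gamma$ which occur at an $F$-point of some $\Gamma$-family. It is closed under multiplication, and $\Gamma_1x\subset W(S)$. Write $\Gamma\subset\cB(F)$ as a countable union of irreducible subsets $\Sigma_i$, and pick $\gamma_i\in\Sigma_i$. The closures of $\Sigma_i$ and $\Sigma_i^{-1}$ are families, so $\gamma_i^{-1}\Sigma_i$ and its inverse lie in $\Gamma_1$. Thus $\Gamma_1$ contains the subgroup generated by the sets $\gamma_i^{-1}\Sigma_i$. This subgroup has countable index in $\Gamma$, and we conclude by Lemma \ref{lem:dense}.
\end{proof}

\begin{lemma}\label{lem:bounded}
In Lemma \ref{lem:family}, suppose also that $\Gamma$ is commutative. Then the graphs of the elements of $\Gamma$ have bounded degree.
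\end{lemma}
\begin{proof}
Let $S$ be as in Lemma \ref{lem:family}. Embed $X$, and a dense affine open subset of $S$, in projective spaces. Write $m$ by means of bihomogeneous forms, of degree $d\ge1$ in $s$.

For $\gamma\in\Gamma$ consider the rational map
\[
S_L\dashrightarrow X_L\times X_L,\qquad s\longmapsto(m_sx,\ m_s\gamma x).
\]
Both $x$ and $\gamma x$ lie over the generic point of $X$, so in the Segre embedding this map is given by forms of degree $2d$. Its image lies in the graph of $\gamma$, since $m_s\gamma=\gamma m_s$ for a dense set of $s$. The image dominates the first factor, and so is dense in the graph. Hence the graph has degree at most $(2d)^{\dim S}\deg S$.
\end{proof}

\subsection{Commutative subgroups}
Up to countable index, a commutative group of birational transformations consists of translations on a torsor over its field of invariants.

\begin{prop}\label{prop:comm}
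Let $L/k$ be finitely generated, and $\Gamma\subset\Bir(L/k)$ a commutative subgroup. There is a subgroup $\Gamma^\circ\subset\Gamma$ of countable index, with fixed field $F$, such that the following hold.
\begin{enumerate}
\item The field $F$ contains the fixed field of every subgroup of countable index in $\Gamma$. In particular, it is stable under the normalizer of $\Gamma$.
\item We have $L=F(P)$, where $P$ is a torsor under a smooth, connected, commutative $F$-group $H$, and $\Gamma^\circ\subset H(F)$. Every subgroup of countable index in $\Gamma^\circ$ is dense in $H$.
\item For every field $F'\supset F$, the centralizer of $\Gamma^\circ$ in $\Bir(P_{F'})$ is $H(F')$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\Gamma^\circ$ of countable index with maximal fixed field $F$. Intersecting with $\Gamma^\circ$ gives (1). An element of $L$ which is algebraic over $F$ is fixed by a subgroup of finite index in $\Gamma^\circ$, and so lies in $F$. Any field is separable over the fixed field of a group of automorphisms. Hence $L/F$ is regular, and $L=F(X)$ for a projective $F$-variety $X$.

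By Lemma \ref{lem:bounded} and \ref{hilb}, the closure $\overline{\Gamma^\circ}\subset\cB$ is of finite type. Let $Z$ be the smooth locus of the union of its components of maximal dimension. Then $\Gamma^\circ\cap Z$ is dense in $Z$.

Composition is a rational map $Z\times Z\dashrightarrow\cB$, and by density it takes values in $\overline{\Gamma^\circ}$. The map $(z,z')\mapsto(z,zz')$ is injective on geometric points. For dimension reasons it therefore sends each component of $Z\times Z$ dominantly to a component of $Z\times Z$. The same holds for $(z,z')\mapsto(z,z^{-1}z')$, which is its inverse. So composition is a commutative birational group law on $Z$.

By Weil's theorem \cite[5.1, Thm.~5]{BLR}, a dense open $Z_0\subset Z$ is dense and open in a smooth commutative $F$-group $H$, compatibly with the group laws. This group acts rationally on $X$. By the regularization theorem \cite{Wei}, \cite{Bri}, we may replace $X$ by a birational $F$-variety on which $H$ acts regularly. After shrinking $Z_0$, each of its points acts by the transformation which it represents.

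For $\gamma\in\Gamma^\circ$, the same dimension argument shows that $z\mapsto\gamma z$ is a birational transformation of $Z$. So there is $\delta\in\Gamma^\circ\cap Z_0$ with $\gamma\delta\in Z_0$, and $\gamma=(\gamma\delta)\delta^{-1}$ is induced by a point of $H(F)$. Now divide $H$ by the scheme-theoretic kernel of its action. Then $\Gamma^\circ$ becomes a dense subgroup of $H(F)$.

By Lemma \ref{lem:dense}, the map $H\times X\to X\times X$, $(h,y)\mapsto(y,hy)$, is dominant. So over $\bar F$ there is a dense orbit. It is open and unique, and thus descends to an open $P\subset X$. As $H$ is commutative, the stabilizer group scheme of a point of $P_{\bar F}$ acts trivially on $P_{\bar F}$, and hence is trivial. Thus $P$ is an $H$-torsor, and $H$ is connected. By (1) and Lemma \ref{lem:dense}, a subgroup of countable index in $\Gamma^\circ$ has a dense orbit in $P_L$, so it is dense in $H$. This proves (2).

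If $g\in\Bir(P_{F'})$ commutes with $\Gamma^\circ$, then by density it commutes with $H$. The rational map $P_{F'}\dashrightarrow H_{F'}$, $y\mapsto g(y)-y$, is then $H$-invariant, and so constant. This proves (3).
\end{proof}

\begin{lemma}\label{lem:intertwine}
Let $P$ and $P'$ be torsors under smooth, connected, commutative $F$-groups $H$ and $H'$. Let $\psi:P'\dashrightarrow P$ be a birational map which conjugates a dense subgroup $\Gamma'\subset H'(F)$ onto a dense subgroup of $H(F)$. Then $\psi$ is an isomorphism, and is equivariant for an isomorphism of $F$-groups $\beta:H'\to H$.
\end{lemma}
\begin{proof}
The locus where $\psi$ is undefined is a proper closed subset stable under $\Gamma'$. By density it is empty. The same applies to $\psi^{-1}$. The morphism $(h,y)\mapsto\psi(hy)-\psi(y)$ is independent of $y$ for $h\in\Gamma'$, and hence for all $h$. It defines $\beta$, and $\psi^{-1}$ defines its inverse.
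\end{proof}

\begin{para}
We will need the Lang--N\'eron theorem, in the following form \cite{Con}. Let $F/k$ be a finitely generated regular extension, and $J$ an abelian variety over $F$. There are an abelian variety $J_0$ over $k$, and a homomorphism $\tau:J_{0,F}\to J$ with finite kernel, such that $J(F)/\tau(J_0(k))$ is finitely generated. If $J$ is the base change of an abelian variety over $k$, one may take that abelian variety for $J_0$, and $\tau=1$.
\end{para}

\begin{lemma}\label{lem:affine}
In Proposition \ref{prop:comm}, suppose that $L/k$ is regular. Suppose also that there is an uncountable simple subgroup $G\subset\Bir(L/k)$ with $\gamma^2\in G$ for all $\gamma\in\Gamma$. Then $H$ is affine.
\end{lemma}
\begin{proof}
If not, $H$ has a nonzero abelian variety $J$ as a quotient \cite[9.2, Thm.~1]{BLR}. Take $J_0$ and $\tau$ as above. A subgroup of countable index in $\Gamma^\circ$ maps into $\tau(J_0(k))$. It is dense in $H$, so $\tau$ is an isogeny. Thus $J_0\ne0$, and there is a surjection $\chi:H\to J_{0,F}$.

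The class of $\chi_*P$ in $H^1(F,J_0)$ has finite order. After replacing $\chi$ by a multiple, there is therefore a morphism $f:P\to J_{0,F}$ with $f(hy)=f(y)+\chi(h)$. Regard $f$ as a point of $J_0(L)$.

The group $G$ acts on $J_0(L)$, and fixes $J_0(k)$. The quotient $\Lambda=J_0(L)/J_0(k)$ is finitely generated, so $\Aut(\Lambda)$ is countable and $G$ acts trivially on $\Lambda$. The action on $J_0(L)$ is then given by a homomorphism from $G$ to the commutative group $\Hom(\Lambda,J_0(k))$, and so is trivial too. In particular $G$ fixes $f$. Hence $2\chi$ vanishes on $\Gamma^\circ$, and so on $H$, a contradiction.
\end{proof}

\section{Recovering the function field}

\subsection{The affine group of a line}

\begin{para}
Let $E$ be an uncountable field, and $L'=E(t)$. For $c\in E$ and $a\in E^\times$ consider the automorphisms
\[
u_c:t\mapsto t+c,\qquad h_a:t\mapsto at
\]
of $\PP^1_E$. They form subgroups $U\simeq E$ and $T\simeq E^\times$ of $\PGL_2(E)$, and $h_au_ch_a^{-1}=u_{ac}$. Thus $T$ acts simply transitively on $U-\{1\}$. The uncountable simple group $\PSL_2(E)$ contains $U$ and the squares in $T$.
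\end{para}

\begin{lemma}\label{lem:central}
In the group of all automorphisms of $\Spec L'$, the following hold.
\begin{enumerate}
\item An element normalizing $U$ acts on $U=E$ by $c\mapsto a\sigma(c)$, for some $a\in E^\times$ and some automorphism $\sigma$ of the field $E$.
\item The centralizer of $U$ is $U$.
\item The centralizer of a subgroup $T_1\subset T$ of countable index is $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
An infinite subgroup of $\PGL_2(E)$ has fixed field $E$. So an element normalizing $U$ or $T_1$ preserves $E$. It therefore has the form $g\sigma$, where $g\in\PGL_2(E)$ and $\sigma\in\Aut(E)$ acts on coefficients.

If $g\sigma$ normalizes $U$, then $g$ fixes $\infty$. So $g=h_au_b$, and $g\sigma$ acts on $U$ by $c\mapsto a\sigma(c)$. This gives (1) and (2).

For (3), note first that an automorphism $\rho$ of $E$ which fixes $T_1\subset E^\times$ is trivial. Indeed $E^\rho$ is uncountable, and if $z\notin E^\rho$ then the elements $z+c$, for $c\in E^\rho$, are distinct modulo $T_1$.

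Suppose that $g\sigma$ centralizes $T_1$. Then $g$ preserves $\{0,\infty\}$. If it fixes both points, then $\sigma$ fixes $T_1$, so $\sigma=1$ and $g\in T$. If it exchanges them, then $\sigma(a)=a^{-1}$ for $a\in T_1$. So $\sigma^2=1$, and $E^\sigma$ is uncountable. But $T_1\cap E^\sigma\subset\{\pm1\}$, which is impossible as $T_1$ has countable index.
\end{proof}

\subsection{Translations and homotheties}

\begin{para}\label{setup}
For the rest of this section, $E/k'$ and $L/k$ are finitely generated regular extensions, with $k'$ uncountable, and
\[
\varphi:\Bir(L'/k')\longrightarrow\Bir(L/k)
\]
is an isomorphism. These groups are uncountable, and hence so is $k$. Put $A=\varphi(U)$ and $B=\varphi(T)$.

Applied to $A$, Proposition \ref{prop:comm} gives a subgroup $A^\circ$, a field $F$, an $F$-group $H$ and a torsor $P$. Applied to $B$, it gives a subgroup $B^\circ$, a field $F_1$ and an $F_1$-group $M$. By Lemma \ref{lem:affine}, with $G=\varphi(\PSL_2(E))$, both $H$ and $M$ are affine.
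\end{para}

\begin{lemma}\label{lem:HM}
We have $A=H(F)$ and $M(F_1)\subset B$. If $k$ has characteristic $p>0$, then $H$ is killed by $p$ and $M$ contains a nontrivial $F_1$-torus. In any characteristic, there is a nonconstant rational map $\Aff^1_{F_1}\dashrightarrow M$.
\end{lemma}
\begin{proof}
The group $B$ preserves $F$, so it normalizes the subgroup of $A$ which fixes $F$ pointwise. This subgroup contains $A^\circ\ne1$, and $B$ is transitive on $A-\{1\}$. Hence $A$ fixes $F$, and $A\subset H(F)$ by Proposition \ref{prop:comm}(3). Now $H(F)$ centralizes $A$, and $M(F_1)$ centralizes $B^\circ$. The first assertion follows from Lemma \ref{lem:central}.

Next we show that $H$ is unipotent. Suppose that its maximal torus $H_t$ is nontrivial. An element $b\in B$, acting on $F$ by $\sigma$, gives a birational map $P^\sigma\dashrightarrow P$ over $F$, where the superscript denotes base change along $\sigma$. By Lemma \ref{lem:intertwine} there is an isomorphism $\beta_b:H^\sigma\to H$ with
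\begin{equation}\label{eq:beta}
bhb^{-1}=\beta_b(h^\sigma)\qquad\text{for all }h\in H(F).
\end{equation}
So $B$ preserves $H_t(F)$, which is nonzero since tori are unirational. By transitivity $H_t(F)=H(F)$, and by density $H=H_t$.

In particular, $H$ receives a nonconstant rational map from $\Aff^1_F$. Lemma \ref{lem:fix} below, whose proof uses only \eqref{eq:beta} and the equality $A=H(F)$, then shows that $B$ fixes $F$. So the uncountable group $B$ embeds in the automorphism group of a torus, which is countable. This contradiction shows that $H$ is unipotent.

Suppose that $k$ has characteristic $p>0$. Then $E\simeq H(F)$ is killed by a power of $p$. So $E$ has characteristic $p$, and by density $H$ is killed by $p$. Moreover, $B^\circ$ is a nontrivial subgroup of $E^\times$, and so is not killed by any power of $p$. Hence $M$ is not unipotent, and its maximal torus is nontrivial.

Finally, $M$ has positive dimension. Tori are unirational, and so are all connected affine groups in characteristic $0$. This gives the last assertion.
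\end{proof}

\begin{lemma}\label{lem:fix}
If there is a nonconstant rational map $f:\Aff^1_F\dashrightarrow H$, then $B$ fixes $F$ pointwise.
\end{lemma}
\begin{proof}
Let $a\in E$ with $a\ne0,-1$. Put $b=\varphi(h_a)$ and $b'=\varphi(h_{1+a})$, and let $\sigma$ and $\sigma'$ be the automorphisms of $F$ which they induce. By \eqref{eq:beta}, the identity $(1+a)c=c+ac$ in $E$ becomes
\[
\beta_{b'}(h^{\sigma'})=h+\beta_b(h^\sigma),\qquad h\in H(F).
\]
Take $h=f(y)$. For all but finitely many $y\in F$ we obtain
\begin{equation}\label{eq:three}
f_2(\sigma'y)=f(y)+f_1(\sigma y),
\end{equation}
where $f_1=\beta_b\circ f^\sigma$ and $f_2=\beta_{b'}\circ f^{\sigma'}$ are again nonconstant rational maps $\Aff^1_F\dashrightarrow H$.

Let $\sigma_1,\dots,\sigma_r$ be the distinct elements among $1,\sigma,\sigma'$. The points $(\sigma_1y,\dots,\sigma_ry)$, for $y\in F$, form a $k$-subspace of $F^r$. By Dedekind's lemma it spans $F^r$ over $F$. As $k$ is infinite, it is Zariski dense in $\Aff^r_F$. So \eqref{eq:three} remains true when the $\sigma_iy$ are replaced by independent variables.

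If $\sigma\ne1$, then one of $1,\sigma,\sigma'$ differs from both of the others. The corresponding variable occurs in just one term of \eqref{eq:three}, so that term is constant, a contradiction. Hence $\sigma=1$. The elements $a\ne0,-1$ generate $E^\times$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:curve}
There is a nonconstant rational map $\Aff^1_F\dashrightarrow H$. Hence $B$ fixes $F$.
\end{lemma}
\begin{proof}
Let $X$ be a $k$-variety with function field $L$, and $\lambda$ a variable. An element $g$ of $\Bir(L(\lambda)/k(\lambda))$ is a birational transformation of $X\times\Aff^1$ over $\Aff^1$. It restricts to an element $g_c\in\Bir(X)$ for all but finitely many $c\in k$. An identity among such transformations and rational functions holds as soon as it holds for infinitely many $c$.

Lemma \ref{lem:HM} provides a nonconstant point $s\in M(F_1(\lambda))$, which we view in $\Bir(L(\lambda)/k(\lambda))$. For almost all $c\in k$ we have $s_c=s(c)\in M(F_1)\subset B$, and infinitely many of these elements are distinct.

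Choose $1\ne u\in A$, and put $v=sus^{-1}$. Then $v_c\in A$ for almost all $c$. So $v$ fixes $F$ and commutes with $A$. By Proposition \ref{prop:comm}(3), $v\in H(F(\lambda))$. As $B$ acts freely on $A-\{1\}$, infinitely many of the $v_c$ are distinct. Hence $v$ is nonconstant.
\end{proof}

\begin{para}\label{origin}
By Lemmas \ref{lem:curve} and \ref{lem:intertwine}, $B$ acts on $P$ by $F$-automorphisms, compatibly with the automorphisms $\beta_b$ of $H$. As $H(F)$ is dense, $a\mapsto\beta_{\varphi(h_a)}$ extends to a ring homomorphism
\[
\theta:E\longrightarrow\End_F(H).
\]

Choose $a\ne0,1$ and put $b=\varphi(h_a)$. The morphism $P\to H$, $y\mapsto b(y)-y$, is equivariant for the automorphism $\theta(a-1)$ of $H$, and so is an isomorphism. Thus $b$ has exactly one fixed point in $P(F)$. Since $B$ is commutative, it fixes this point. Taking it as origin, we identify $P$ with $H$. Then $L=F(H)$, the group $A$ acts by translations, and $B$ acts by group automorphisms.

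We note two consequences.
\begin{enumerate}
\item A closed $F$-subgroup of $H$ which is stable under $B$ and has a nonzero $F$-point contains $H(F)$, and so is $H$.
\item Every automorphism of the $F$-group $H$ gives an element of $\Bir(L/k)$ which normalizes $A$. By Lemma \ref{lem:central}(1), it acts on $H(F)=E$ by a map $c\mapsto a\sigma(c)$.
\end{enumerate}
\end{para}

\subsection{Identification with the additive group}

\begin{para}\label{tits}
We recall two results of Tits, over a field $F$ of characteristic $p>0$. A smooth connected unipotent $F$-group is \emph{wound} if it has no subgroup isomorphic to $\Ga$. First, a smooth connected commutative affine $F$-group killed by $p$ is a product $V\times W$, where $W$ is wound and $V\simeq\Ga^r$, and the subgroup $V$ is uniquely determined \cite[Thm.~B.2.5]{CGP}. Second, every action of an $F$-torus on a wound group by group automorphisms is trivial \cite[Prop.~B.4.4]{CGP}.
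\end{para}

\begin{lemma}\label{lem:vector}
We have $H\simeq\Ga^r$ for some $r\ge1$.
\end{lemma}
\begin{proof}
We saw in the proof of Lemma \ref{lem:HM} that $H$ is unipotent. This suffices in characteristic $0$, so suppose that the characteristic is $p>0$.

Translate the curve of Lemma \ref{lem:curve} so that it passes through $0$. The subgroup generated by its images under $B$ is $H$, by \ref{origin}(1). This subgroup is dominated by a product of finitely many of these curves. Hence $H$ is unirational over $F$.

Let $g\in F(H)$ be fixed by $B^\circ$. There are countably many $B^\circ$-orbits in $H(F)$, so $g$ takes countably many values on the $F$-points of its domain. Since $H$ is unirational and $F$ is uncountable, $g$ is constant. Thus $F_1=F$.

By Lemma \ref{lem:HM}, $M$ now contains a nontrivial $F$-torus $S$. It acts faithfully on an $M$-torsor which is birational to $H$. This gives a rational action $\alpha:S\times H\dashrightarrow H$, defined at the generic point of each fibre over $S$. The points of $S(F)$ are dense in $S$ and lie in $B$, so they act by group automorphisms. Hence
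\[
\alpha(s,h)=\alpha(s,h+h')-\alpha(s,h')
\]
as rational maps on $S\times H\times H$. For a given geometric point $(s,h)$, the right side is defined when $h'$ is general. So $\alpha$ is a morphism, and is a nontrivial action of $S$ on the group $H$.

By \ref{tits}, $H$ is not wound. Its vector subgroup $V$ is therefore nonzero. It is stable under $B$, and so $V=H$ by \ref{origin}(1).
\end{proof}

\begin{lemma}\label{lem:rank}
We have $r=1$.
\end{lemma}
\begin{proof}
Suppose that $r\ge2$. For $y\in F^\times$ let $\tau_y$ be the automorphism
\[
(x_1,x_2,\dots,x_r)\longmapsto(x_1+yx_2,x_2,\dots,x_r)
\]
of $H$. Rescale the identification $H(F)=E$ by an element of $E^\times$, so that $(1,0,\dots,0)$ corresponds to $1$. This does not affect \ref{origin}(2). Each $\tau_y$ fixes $1$, and so is an automorphism of the field $E$. All the $\tau_y$ have the same fixed field $E_0=\{x_2=0\}$.

In characteristic $p$ the automorphism $\tau_1$ has order $p$, so $[E:E_0]=p$. This is impossible, as $E$ has infinitely many automorphisms over $E_0$.

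In characteristic $0$ choose $z\in E-E_0$, and put $\delta=\tau_1z-z$. This is a nonzero element of $E_0$, and
\[
(\tau_1-1)^2(z^2)=(z+2\delta)^2-2(z+\delta)^2+z^2=2\delta^2\ne0.
\]
This contradicts $(\tau_1-1)^2=0$.
\end{proof}

\begin{thm}\label{thm:main}
In the situation of \ref{setup}, there is an isomorphism of fields $\theta:E(t)\to L$, with $k\subset\theta(E)$, which induces $\varphi$ on $U\rtimes T$.
\end{thm}
\begin{proof}
By Lemmas \ref{lem:vector} and \ref{lem:rank}, $H\simeq\Ga$. In any characteristic the automorphisms of $\Ga$ over $F$ are the scalars. So the map $\theta$ of \ref{origin} is an embedding of fields $E\to F$. It is surjective, because $B$ is transitive on $H(F)-\{0\}$.

Choose the coordinate $x$ on $H$ so that $\varphi(u_1)$ is translation by $1$. Then $L=F(x)$, and $\varphi(h_a)$ is the map $x\mapsto\theta(a)x$. Since $u_a=h_au_1h_a^{-1}$, the map $\varphi(u_a)$ is $x\mapsto x+\theta(a)$. We extend $\theta$ by setting $\theta(t)=x$.
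\end{proof}

\section{Applications}

\subsection{Transformations preserving the ruling}
We keep the notation of Theorem \ref{thm:main}, and use $\theta$ to identify $E(t)$ with $L$. Then $\varphi$ is an isomorphism between two subgroups of $\Aut(\Spec L)$, and it is the identity on $U\rtimes T$. Let
\[
J=\PGL_2(E)\rtimes\Bir(E/k')
\]
be the subgroup of $\Bir(L/k')$ which preserves $E$. The next result completes the proof of Theorem \ref{main2}.

\begin{prop}\label{prop:jonq}
The map $\varphi$ is the identity on $J$. In particular, $k$ is contained in the fixed field of $\Bir(E/k')$ in $E$.
\end{prop}
\begin{proof}
Suppose that $g$ normalizes a subgroup on which $\varphi$ is the identity. Then $g^{-1}\varphi(g)$ centralizes that subgroup. By Lemma \ref{lem:central}, the centralizer of $U\rtimes T$ is $U\cap T=1$. Hence $\varphi(g)=g$ for $g\in\Bir(E/k')$. As $\varphi(g)$ fixes $k$, this proves the second assertion.

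It remains to treat $w:t\mapsto-1/t$, which generates $\PGL_2(E)$ together with $U\rtimes T$. It normalizes $T$, so $\varphi(w)\in wT$ is the map $t\mapsto-a/t$ for some $a\in E^\times$. A nonscalar invertible $2\times2$ matrix has scalar cube exactly when the square of its trace equals its determinant. So $t\mapsto1-a/t$ has order $3$ exactly when $a=1$. As $u_1w$ has order $3$, so does $u_1\varphi(w)$, and therefore $\varphi(w)=w$.
\end{proof}

\subsection{Large fields}
For large fields, the field of constants can be read off from the function field. The following lemma is well known.

\begin{lemma}\label{lem:large}
Let $L/k$ be a finitely generated regular extension. Every large subfield $K\subset L$ is contained in $k$.
\end{lemma}
\begin{proof}
Suppose that $z\in K-k$. Then $z$ is transcendental over $k$. Complete it to a transcendence basis $z,z_2,\dots,z_d$ of $L/k$, and let $k_1$ be the algebraic closure of $k(z_2,\dots,z_d)$ in $\bar L$. The compositum $Lk_1$ is a function field in one variable over $k_1$, and $z\notin k_1$.

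Let $k_0$ be the prime field. Choose a smooth projective curve $C$ of genus $2$ over $k_0(z)$ which has a rational point and nonconstant moduli. It is not isotrivial over $k_1$. By the Mordell conjecture for function fields, due to Manin, Grauert and Samuel \cite{Sam}, the set $C(Lk_1)$ is finite. But $C(K)$ is infinite, as $K$ is large.
\end{proof}

\begin{para}
Corollary \ref{main3} follows. Indeed, the lemma gives $\theta(k')\subset k$ and $\theta^{-1}(k)\subset k'$.
\end{para}

\subsection{Cremona groups}
We now specialize to projective space. The case $k'=k$ of the next result is Theorem \ref{main1}.

\begin{thm}\label{thm:cremona}
Let $k'$ be an uncountable field, and $X$ a variety over a field $k$, with $\Bir(X)\simeq\Cr_n(k')$. Then $X$ is birational over $k$ to $Z\times\PP^n$, for a $k$-variety $Z$ with $k(Z)\simeq k'$. If $k'$ is large, or if $\dim X\le n$, then $Z=\Spec k$.
\end{thm}
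\begin{proof}
Apply Theorem \ref{thm:main} with $E=k'(t_2,\dots,t_n)$. The fixed field of $\Bir(E/k')$ is $k'$, so $k\subset\theta(k')$ by Proposition \ref{prop:jonq}. The field $\theta(k')$ lies between $k$ and $k(X)$. It is thus a finitely generated regular extension of $k$, and is the function field of a $k$-variety $Z$. By construction $k(X)$ is purely transcendental of degree $n$ over $k(Z)$.

If $k'$ is large, then $k(Z)=k$ by Lemma \ref{lem:large}. If $\dim X\le n$, then $\dim Z=0$, and again $k(Z)=k$.
\end{proof}

\begin{para}\label{example}
The factor $Z$ cannot be omitted. Let $C$ be a smooth projective complex curve of genus at least $3$ with no nontrivial automorphisms. Let $k$ be the union of the fields $\CC(C^m)$, $m\ge1$, and put $Z=C_k$. Renumbering the factors shows that $k(Z)\simeq k$ as abstract fields.

Over any field, a rational map from $\PP^n$ to a curve of positive genus is constant. So a birational transformation of $Z\times\PP^n$ covers an automorphism of $Z$, which must be the identity. Hence
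\[
\Bir(Z\times\PP^n)=\Cr_n(k(Z))\simeq\Cr_n(k),
\]
although $Z\times\PP^n$ is not rational. For this field $k$, the answer to Question \ref{q} is no.
\end{para}

\begin{cor}\label{cor:aut}
Let $k$ be an uncountable field, $n\ge2$, and $\varphi$ an automorphism of $\Cr_n(k)$. Let $J\subset\Cr_n(k)$ be the subgroup preserving the projection $\Aff^n\to\Aff^{n-1}$. After composing $\varphi$ with an inner automorphism and one induced by an automorphism of $k$, it is the identity on $J$ and on $\PGL_{n+1}(k)$.
\end{cor}
\begin{proof}
The proof of Theorem \ref{thm:cremona}, with $X=\PP^n$, shows that $\theta(k)=k$. So $\theta$ is the composite of an automorphism of $k$, acting on coefficients, and a Cremona transformation. By Proposition \ref{prop:jonq} we may thus assume that $\varphi$ is the identity on $J$.

The maps $(t_i)\mapsto(a_it_i+c_i)$, with $a_i\in k^\times$ and $c_i\in k$, form a subgroup of $J$. Its centralizer in $\Cr_n(k)$ is trivial: a transformation commuting with all translations is a translation, and no nontrivial translation commutes with the diagonal maps. The permutations of the coordinates normalize this subgroup, and so are fixed by $\varphi$.

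Finally, $J\cap\PGL_{n+1}(k)$ contains the stabilizer of the centre of the projection. This is a maximal subgroup of $\PGL_{n+1}(k)$, and it does not contain all the permutations. So $\varphi$ is the identity on $\PGL_{n+1}(k)$.
\end{proof}

\begin{para}
If $k$ is algebraically closed, then $\Cr_2(k)$ is generated by $J$ and $\PGL_3(k)$, by the Noether--Castelnuovo theorem, which holds in every characteristic. So Corollary \ref{cor:aut} implies Corollary \ref{main4}.
\end{para}

\begin{thebibliography}{CERUS}

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Ergeb. Math. Grenzgeb. (3) 21, Springer, 1990.

\bibitem[Bri]{Bri} M.~Brion, \emph{On models of algebraic group actions}, Proc. Indian Acad. Sci. Math. Sci. 132 (2022).

\bibitem[Can]{Can} S.~Cantat, \emph{Morphisms between Cremona groups, and characterization of rational varieties}, Compos. Math. 150 (2014), 1107--1124.

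\bibitem[CRX]{CRX} S.~Cantat, A.~Regeta and J.~Xie, \emph{Families of commuting automorphisms, and a characterization of the affine space}, Amer. J. Math. 145 (2023), 413--434.

\bibitem[CERUS]{CERUS} N.~Chen, L.~Esser, A.~Regeta, C.~Urech and I.~van Santen, \emph{Characterizing varieties using birational transformations}, preprint, 2025.

\bibitem[Con]{Con} B.~Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006), 37--108.

\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[Des]{Des} J.~D\'eserti, \emph{Sur les automorphismes du groupe de Cremona}, Compos. Math. 142 (2006), 1459--1478.

\bibitem[Kle]{Kle} S.~Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[Pop]{Pop} F.~Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996), 1--34.

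\bibitem[Ram]{Ram} C.~P.~Ramanujam, \emph{A note on automorphism groups of algebraic varieties}, Math. Ann. 156 (1964), 25--33.

\bibitem[RUS]{RUS} A.~Regeta, C.~Urech and I.~van Santen, \emph{Group theoretical characterizations of rationality}, preprint, 2024.

\bibitem[Sam]{Sam} P.~Samuel, \emph{Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell}, Publ. Math. IH\'ES 29 (1966), 55--62.

\bibitem[Wei]{Wei} A.~Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. 77 (1955), 355--391.

\end{thebibliography}

\end{document}
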